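\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\title[Stability for the connection Laplacian]{Logarithmic stability of the inverse problem for the connection Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\p{\partial}
\def\e{\varepsilon}
\def\Mt{\widetilde M}
\def\T{\mathcal T}
\def\U{\mathcal U}
\def\G{\mathcal G}
\def\D{\mathcal D}
\def\N{\mathcal N}
\def\bc{\mathbf c}
\def\bs{\mathbf s}
\def\Hess{\operatorname{Hess}}
\def\re{\operatorname{Re}}
\def\Id{\mathrm{Id}}
\newcommand{\ip}[1]{\langle #1\rangle}

\subjclass[2020]{35R30, 58J45, 53C05}

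\begin{document}

\begin{abstract}
We study the wave equation of a connection Laplacian with a potential on a Hermitian vector bundle over a given compact Riemannian manifold with boundary. We prove that the Dirichlet-to-Neumann map on any open part of the boundary, measured for any time above the sharp threshold, determines the bundle, the connection and the potential up to gauge with logarithmic stability. No condition is imposed on the geodesics, and the constants do not depend on the rank. This proves a conjecture of Kurylev, Oksanen and Paternain, with one logarithm in place of the conjectured two.
\end{abstract}

\maketitle

\section{Introduction}

The inverse problem for the connection Laplacian asks whether a gauge field can be recovered from boundary measurements of the waves that it scatters. For scalar wave equations, uniqueness in arbitrary geometry follows from the Boundary Control method \cite{B,BK} and Tataru's unique continuation theorem \cite{T}. Non-abelian connections on Euclidean domains were treated in \cite{FU,E}. Kurylev, Oksanen and Paternain \cite{KOP} proved uniqueness for arbitrary Hermitian bundles over arbitrary compact manifolds, with partial data and in the sharp time.

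We are concerned with stability. On simple manifolds, a magnetic potential is recovered with H\"older stability by geometric optics, see e.g.\ \cite{Mo,LQSY}. Without assumptions on the geodesics, stability has been studied for scalar operators without first order terms. Continuity of the inverse was proved in \cite{AKKLT}. Double-logarithmic estimates were obtained for the metric in \cite{BKL,BILL}, for the potential in \cite{FO}, and for both in \cite{Lu}. They rest on the quantitative unique continuation of \cite{BKL16,LL}. In view of the instability results \cite{KRS,BLOS} for related problems, a H\"older estimate is not expected in general.

In the introduction of \cite{KOP} it is conjectured that, for the trivial bundle over any given manifold, the full Dirichlet-to-Neumann map determines the gauge orbit of a connection with a double-logarithmic modulus of continuity. To our knowledge this has remained open, even for line bundles. The purpose of this paper is to prove the conjecture in a stronger form.

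\medskip
Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$ with boundary, and let $\nu$ be the inward unit normal. Let $\Gamma\subset\p M$ be open, let $\Gamma'\subset\Gamma$ be compact and nonempty, and let
\begin{equation}\label{time}
T>\max_{x\in M}d_M(x,\Gamma).
\end{equation}
For $i=1,2$, let $E_i\to M$ be a smooth Hermitian vector bundle with a compatible connection $\nabla^i$, of curvature $F_i$, and a smooth symmetric potential $V_i\in C^\infty(M;\operatorname{End}E_i)$. Put $P_i=(\nabla^i)^*\nabla^i+V_i$. For $f\in C_0^\infty((0,2T)\times\Gamma;E_i)$, let $u_i^f$ solve
$$(\p_t^2+P_i)u=0,\qquad u|_{(0,2T)\times\p M}=f,\qquad u|_{t=0}=\p_tu|_{t=0}=0.$$
The Dirichlet-to-Neumann map is $\Lambda_if=\nabla^i_\nu u_i^f|_{(0,2T)\times\Gamma}$.

We suppose that $E_1|_\Gamma$ and $E_2|_\Gamma$ are identified as Hermitian bundles, and denote by $\mathfrak a$ the difference of the connections induced on $\Gamma$ by $\nabla^2$ and $\nabla^1$. Our a priori bounds are
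\begin{equation}\label{apriori}
|F_i|+|\nabla F_i|+|V_i|+|\nabla V_i|\le K\ \text{ on }M,\qquad |\mathfrak a|+|\nabla\mathfrak a|\le K\ \text{ on }\Gamma .
\end{equation}
Endomorphisms are always measured in the operator norm.

\begin{definition}
The data are \emph{$\delta$-close} if $\|(\Lambda_1-\Lambda_2)f\|_{L^2}\le\delta\|f\|_{H^1}$ for all $f\in C_0^\infty((0,2T)\times\Gamma;E_1)$, where the $H^1$-norm is defined by $\nabla^1$.
\end{definition}

\begin{main}\label{main1}
There exist $C,\gamma,\delta_0>0$, depending only on $(M,g),\Gamma,\Gamma',T,K$, such that the following holds. Suppose that \eqref{time} and \eqref{apriori} hold, and that the data are $\delta$-close with $0<\delta<\delta_0$. Then there is a smooth unitary bundle isomorphism $\U:E_1\to E_2$, covering the identity of $M$ and equal to the identity over $\Gamma'$, such that
$$\big\|\U^{-1}\nabla^2\,\U-\nabla^1\big\|_{L^\infty(M)}+\big\|\U^{-1}V_2\,\U-V_1\big\|_{L^\infty(M)}\le C\,|\log\delta|^{-\gamma}.$$
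\end{main}

The bundles are not assumed to be isomorphic. Their isomorphism class is determined by data of a finite precision $\delta_0$, which does not depend on the rank. By finite speed of propagation, the threshold in \eqref{time} cannot be lowered.

A special case is the conjecture of \cite{KOP}. We take the measurement time to be $2T$, as in \cite[Thm.~1.1]{KOP}.

\begin{main}\label{main2}
Let $\Gamma=\p M$ and $T>\max_x d_M(x,\p M)$. Let $d+A$ and $d+B$ be Hermitian connections on $M\times\mathbb C^k$ with $\|A\|_{C^2},\|B\|_{C^2}\le K$, and let the potentials be zero. If $\|\Lambda_A-\Lambda_B\|_{H^1_0\to L^2}\le\delta<\delta_0$, then there is a smooth $U:M\to U(k)$ with $U|_{\p M}=\Id$ such that
$$\big\|B-U^{-1}AU-U^{-1}dU\big\|_{L^\infty(M)}\le C\,|\log\delta|^{-\gamma}.$$
The constants $C,\gamma,\delta_0>0$ depend only on $(M,g),T,K$.
\end{main}

Let us describe the proof. In Section \ref{sec-uc} we continue smallness of waves up to a distance $h$ from the light cone, with a loss that is polynomial in $h$. As in \cite{R,T,RZ}, the wave is regularized by a Gaussian in time. We then apply an elementary Carleman estimate to all its time derivatives, in thin layers between hyperboloids. Each layer costs a fixed factor, and only $O(\log\frac1h)$ layers are needed. This is why a second logarithm does not appear.

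In Section \ref{sec-transfer}, the polar decomposition of the control operators (cf.\ \cite{BV}) gives a contraction $L^2(E_1)\to L^2(E_2)$ that approximately preserves boundary traces. We show that, after smoothing, it almost intertwines $P_1$ with $P_2$ and almost commutes with multiplication by functions. In Section \ref{sec-gauge} we average this operator to obtain a bundle map. Averaging at a scale coarser than the localization error was used to recover a scalar potential in \cite[Sec.~5]{Lu}, and averaging by parallel transport appears in \cite{BIKL}. The resulting map is almost parallel and almost the identity on $\Gamma'$, so it is almost unitary everywhere. No eigensections or fibrewise compactness are used, which gives the independence of the rank.

\smallskip
The metric is fixed throughout, as it is in the conjecture. We make no claim that the exponent $\gamma$ is sharp. The natural compactness class for connections suggests the following problem.

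\smallskip
{\bf Question.} \emph{Does a version of Theorem \ref{main1} hold if the curvatures are only bounded in $L^p$, $p>n/2$?}

\section{Preliminaries}

We embed $(M,g)$ in a closed Riemannian manifold $\Mt$ of the same dimension. The distance $d$ and the open balls $B(p,r)$ refer to $\Mt$. For $x\in M$ put $d_\p(x)=d(x,\p M)$, and for $z\in\p M$ put $z^t=\exp_z(t\nu)$. Choose an open set $\Gamma_0$ with $\Gamma'\subset\Gamma_0\Subset\Gamma$ and $T_0:=\max_xd_M(x,\Gamma_0)<T$. Put $t_0=(T-T_0)/6$. Fix $r_0>0$ so small that
\begin{itemize}
\item $10r_0<\min\{1,t_0,\operatorname{inj}\Mt\}$;
\item $(z,t)\mapsto z^t$, $|t|\le10r_0$, is a tubular neighbourhood of $\p M$;
\item all boundary points within distance $10r_0$ of $\Gamma'$ lie in $\Gamma_0$.
\end{itemize}

Constants $C,c>0$ may change from line to line. They depend only on $(M,g),\Gamma,\Gamma',T,K$, and on finitely many auxiliary radii and exponents chosen in terms of these. We set
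$$L=\log(1/\delta),\qquad h=L^{-\kappa},\qquad h'=L^{-\kappa'},$$
where $\kappa,\kappa'\in(0,\frac14)$, and we always take $\delta$ sufficiently small. A quantity is \emph{negligible} if it is at most $\exp(-L^c)$. A sum of $L^C$ negligible terms is negligible. Statements about families of sections or base points are understood with uniform constants. The phrase ``for all small $\kappa$'' means for all $\kappa$ below a threshold determined by the constants in the hypotheses. We drop the index $i$ when it plays no role.

\subsection{Estimates independent of the rank}
In a coordinate ball or half-ball centred at $x$, let $\Pi_xv$ be the extension of $v\in E_x$ by parallel transport along rays. In this gauge the connection form is $A_j(y)=\int_0^1ty^kF_{kj}(ty)\,dt$. Hence, for $|v|\le1$,
\begin{equation}\label{radial}
|\nabla\Pi_xv|\le C|y|,\qquad|\nabla\nabla\Pi_xv|\le C .
\end{equation}
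In geodesic normal coordinates, the antisymmetry of $F$ also gives $|\nabla^*\nabla\Pi_xv|\le C|y|$.

In these gauges $P$ is the scalar Laplacian plus lower order terms with bounded coefficients. The scalar $L^2$-based estimates can therefore be applied componentwise, with constants independent of the rank. In particular, for $f$ in the Dirichlet domain $D(P)=H^2\cap H^1_0$,
\begin{equation}\label{elliptic}
\|\nabla_\nu f\|_{H^{1/2}(\p M)}\le C\|f\|_{H^2}\le C(\|Pf\|+\|f\|),\qquad
\|\nabla_\nu f\|^2_{L^2(\p M)}\le C\|f\|_{H^1}\|f\|_{H^2}.
\end{equation}
Norms without a subscript are $L^2$-norms, or operator norms on $L^2$.

\subsection{Gaussian regularization}
Since $P\ge-K$, the operators $\bc(t)=\cos(t\sqrt P)$ and $\bs(t)=\sin(t\sqrt P)/\sqrt P$ have norm at most $Ce^{C|t|}$. They propagate supports with speed at most one \cite[Sec.~2.3]{KOP}. Integration by parts and \eqref{elliptic} give
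\begin{equation}\label{tail}
\Big\|\int\theta(t)\bs(t)\phi\,dt\Big\|_{H^2}\le C\|\phi\|\int(|\theta|+|\theta''|)e^{C|t|}\,dt .
\end{equation}
Let $G_\lambda(t)=(\lambda/2\pi)^{1/2}e^{-\lambda t^2/2}$. Then
\begin{equation}\label{subord}
\bc(t)e^{-P/2\lambda}=\int G_\lambda'(t-t')\,\bs(t')\,dt' .
\end{equation}
Splitting this integral by a smooth cutoff at scale $h$ and using \eqref{tail}, we obtain the following.

\begin{lemma}\label{speed}
Let $\rho$ be $1$-Lipschitz, let $\phi$ be supported in $\{\rho\ge T'\}$ with $\|\phi\|\le1$, and let $|t|\le T$ and $h^3/2\le\e\le2h^3$. Then $\bc(t)e^{-\e P}\phi$ is the sum of a section supported in $\{\rho\ge T'-|t|-h/2\}$ and a section that is negligible in $H^2(M)$.
\end{lemma}

A \emph{wave} is a smooth solution of $(\p_t^2+P)u=0$ on $\R\times M$ that vanishes on $\R\times\p M$ and satisfies $\|u(t)\|_{H^2}\le L^Ce^{C|t|}$. For $\lambda\ge1$, the section $u_\lambda=G_\lambda*u=e^{-P/2\lambda}u$ is again a wave. Cram\'er's inequality for Hermite polynomials gives $|G_\lambda^{(j)}(t)|\le C(\lambda^jj!)^{1/2}\lambda^{1/2}e^{-\lambda t^2/4}$. Thus, if $\Omega\subset[-C,C]\times M$ and all time translates of $\Omega$ by at most $b$ lie in $\Omega'$, then
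\begin{equation}\label{moll}
\|\p_t^ju_\lambda\|_{L^2(\Omega)}\le C(\lambda^jj!)^{1/2}\big(\|u\|_{L^2(\Omega')}+L^Ce^{-\lambda b^2/8}\big),\qquad j\ge0 .
\end{equation}
The same holds for $\nabla u$, for $\nabla_\nu u$ on $\p M$, and with $L^\infty$ in place of $L^2$ in time.

For $\Omega\subset\R\times\Mt$, let $\Omega_h$ be the set of points at distance at least $h$ from the complement of $\Omega$, in the metric $|t-t'|+d(x,x')$.

\begin{definition}\label{def-small}
A wave $u$ is \emph{small in $\Omega$} if, for some $\kappa$, the $H^1$-norm of $e^{-h^3P}u(t)$ on $\{x\in M:(t,x)\in\Omega_h\}$ is negligible uniformly in $t$. Its \emph{trace is small in $\Omega$} if the same holds for the $L^2$-norm of $\nabla_\nu e^{-h^3P}u(t)$ on $\{x\in\p M:(t,x)\in\Omega_h\}$.
\end{definition}

The precise scales in this definition do not matter. Suppose that $e^{-\e'P}u$ is negligible on $\Omega_{Ch'}$ in the above sense, with $0\le\e'\le2h'^3$. Then \eqref{moll} with $b=ch/2$ shows that
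\begin{equation}\label{coarsen}
e^{-\e P}u\ \text{ is negligible on }\Omega_{ch}\quad\text{for all }\kappa<\kappa',\ \ h^3/2\le\e\le h^3,
\end{equation}
and any fixed $c>0$. The same is true for traces.

\subsection{Separation by distance functions}
We use a standard corner-cutting argument, cf.\ \cite{KKL}.

\begin{lemma}\label{separate}
Fix $r\in(0,r_0]$. Let $o,p,x$ lie in this order on a minimizing geodesic of $\Mt$, with $d(o,p)=r\le d(p,x)$. If $d(x,y)\ge h^{1/3}$ and $d(o,y)\ge d(o,x)-4h$, then $d(p,y)\ge d(p,x)+4h$.
\end{lemma}

\begin{proof}
Suppose not. Then $|d(p,y)-d(p,x)|\le4h$, and $d(o,p)+d(p,y)-d(o,y)\le8h$. Let $\alpha$ be the angle at $p$ between $[px]$ and a minimizing geodesic $[py]$. Cutting the corner of the path $[op]\cup[py]$ inside $B(p,r/2)$ shortens it by at least $c\alpha^2$. Hence $\alpha\le C\sqrt h$. Since $\exp_p$ is Lipschitz on bounded sets, $d(x,y)\le C\sqrt h<h^{1/3}$, a contradiction.
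\end{proof}

\section{Unique continuation up to the light cone}\label{sec-uc}

Throughout this section a radius $r\in(0,r_0]$ is fixed, and $p\in\Mt$ is arbitrary.

\subsection{A Carleman estimate between hyperboloids}
Let $\rho=\text{const}-d(p,\cdot)$. Given $N,\tau,\varrho>0$ and $\sigma_*\in(0,1]$, define on $\{|t|<\rho\}$
\begin{equation}\label{weight}
\sigma=\sqrt{\rho^2-t^2},\quad Y=N\log\frac\sigma{\sigma_*},\quad Z=\log\frac\rho\varrho,\quad\Phi=\tau\big(e^Y-e-e^5Z^2\big).
\end{equation}

\begin{lemma}\label{carleman}
There are $N_0,C_1$ such that the following holds for $\tau\ge N\ge N_0$. Let $q$ be a smooth section over $\R\times M$ that vanishes on $\R\times\p M$ and is supported in
$$\{r/4\le d(p,\cdot)\le6r,\ \ |t|<\rho\le1,\ \ 0\le Y\le5,\ \ |Z|\le2\}.$$
Put
$$\mathcal E(q)=\frac{\sigma_*^2}{N^{3/2}\varrho\,\tau}\|e^\Phi\p_tq\|+\|e^\Phi(\p_t^2+P)q\|+\|e^\Phi\nabla_\nu q\|_{L^2(\R\times\p M)} .$$
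Then $\|e^\Phi q\|\le C_1\mathcal E(q)$ and $\|e^\Phi\nabla q\|\le C_1N^2\tau\sigma_*^{-2}\mathcal E(q)$, where $\nabla$ is the spatial derivative.
\end{lemma}

\begin{proof}
In this proof all constants are independent of $N,\tau,\sigma_*,\varrho$. We use the Lorentzian metric $\mathbf g=-dt^2+g$ and the operator $\Box=-\p_t^2-\nabla^*\nabla$. Complete
$$e_0=\frac{t\nabla\rho+\rho\,\p_t}\sigma,\qquad e_1=\frac{\rho\nabla\rho+t\,\p_t}\sigma=\operatorname{grad}\sigma$$
to a $\mathbf g$-orthonormal frame, with dual frame $e^\alpha$. Write $\nabla_\alpha=\nabla_{e_\alpha}$ and $|Dw|^2=\sum_{\alpha\ge0}|\nabla_\alpha w|^2$. The symbol $O(\cdot)$ refers to components in this frame. Note that
\begin{equation}\label{e0}
e_0=\frac\sigma\rho\,\p_t+\frac t\rho\,e_1 .
\end{equation}
The tensor $\Hess\rho$ is bounded and annihilates $e_0,e_1$, and $\sigma\Hess\sigma=-e^0\otimes e^0+\rho\Hess\rho$. So $\log\sigma$ and $\log\rho$ have differentials $O(\sigma^{-1})$ and Hessians $O(\sigma^{-2})$. With $m=\tau Ne^Y/\sigma$ and $X=\operatorname{grad}\Phi$, it follows that
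\begin{equation}\label{hess}
X=m\big(e_1+O(N^{-1})\big),\qquad\Hess\Phi=\frac m\sigma\big(Ne^1\otimes e^1+O(1)\big),\qquad\Box\Phi=\frac m\sigma\big(N+O(1)\big).
\end{equation}

Let $w=e^\Phi q$, $Q=\Box w+\mathbf g(X,X)w$ and $B=-2\nabla_Xw$. Then $e^\Phi\Box q=Q+B-(\Box\Phi)w$. Let $\mu=-(N+A)m/\sigma$, where $A\in[1,N]$ is chosen below. Integration by parts gives
\begin{align*}
\re\ip{Q,B+\mu w}=\int\Big[&2\Hess\Phi(\nabla w,\nabla w)+2\Hess\Phi(X,X)|w|^2\\
&-(\Box\Phi+\mu)\big(\mathbf g(\nabla w,\nabla w)-\mathbf g(X,X)|w|^2\big)\Big]+\mathcal R,
\end{align*}
where $\nabla w$ is here the space-time derivative. The remainder $\mathcal R$ has three parts.
\begin{itemize}
\item The curvature term is at most $C\int\frac m\sigma|Dw||w|$. Indeed, $F$ is spatial, and $X$ lies in the span of $\p_t$ and $\nabla\rho$ with spatial part at most $Cm/\sigma$.
\item The term containing $d\mu$ is at most $C\int N^2m\sigma^{-2}|Dw||w|$.
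\item Since $w=0$ on $\p M$, the boundary term is at most $C\int_{\R\times\p M}\frac m\sigma|\nabla_\nu w|^2$.
\end{itemize}
As $m\sigma\ge\tau N\ge N^2$, the first two parts are at most $C\int\frac m\sigma(|Dw|^2+m^2|w|^2)$. By \eqref{hess}, the interior terms are therefore bounded below by the integral of
$$\frac m\sigma\Big[2N\big(|\nabla_1w|^2+m^2|w|^2\big)+A\big(|Dw|^2-2|\nabla_0w|^2-2m^2|w|^2\big)-C_2\big(|Dw|^2+m^2|w|^2\big)\Big],$$
with $C_2$ independent of $A$. Take $A=C_2+1$. By \eqref{e0},
$$|\nabla_0w|\le|\nabla_1w|+Cm|w|+\frac\sigma\rho\,e^\Phi|\p_tq| .$$
Hence, for large $N$, the integrand is at least
$$\frac m\sigma\Big[|Dw|^2+Nm^2|w|^2-C\frac{\sigma^2}{\rho^2}e^{2\Phi}|\p_tq|^2\Big].$$

On the other hand,
$$\re\ip{Q,B+\mu w}\le\|Q+B\|^2+\|\mu w\|^2\le C\|e^\Phi(\p_t^2+P)q\|^2+C\int\frac{N^2m^2}{\sigma^2}|w|^2 .$$
The last term is absorbed for large $N$, because $N^2m^2/\sigma^2\le m^3/\sigma$. On the support of $q$, the functions $\sigma,\rho,m$ are comparable to $\sigma_*,\varrho$ and $m_*=\tau N/\sigma_*$. Dividing by $Nm_*^3/\sigma_*$, we get
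$$\|w\|+N^{-1/2}m_*^{-1}\|Dw\|\le C\mathcal E(q).$$
Finally $\nabla\rho=(\rho e_1-te_0)/\sigma$, so $e^\Phi|\nabla q|\le C\sigma^{-1}(|Dw|+m|w|)$.
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{tip}
Given $\beta>0$, the following holds for all small $\kappa$. Let $r'\in[r/2,r]$, $h\le R\le5r$ and $\rho=R+r'-d(p,\cdot)$. Let $v$ be a wave such that, for $|t|\le R+h$,
\begin{equation}\label{tip-hyp}
\|v(t)\|_{H^1(M\cap\{\rho\ge R\})}+\|\nabla_\nu v(t)\|_{L^2(\p M\cap\{|t|\le\rho\le R+h\})}\le\exp(-L^\beta).
\end{equation}
Then $e^{-h^3P}v(0)$ is negligible in $H^1(M\cap\{\rho\ge h\})$.
\end{lemma}

\begin{proof}
Put $a=1/3200$, and fix $N\ge\max\{N_0,10\}$ so that $300C_1/\sqrt{aN}\le1/e$. Let
$$\sigma_k=6re^{-k/N},\qquad\lambda_k=10^{-4k}L^\beta,\qquad0\le k\le k_*,$$
where $k_*$ is the first index with $\sigma_k\le h/2$. Since $k_*\le C\log(1/h)$, we have $\lambda_k\ge h^CL^\beta$. We take $\kappa$ so small that $\lambda_k\ge h^{-6}$. Define
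\begin{gather*}
\Omega_k=\{(t,x)\in\R\times M:\ 0<\rho\le R+h,\ \rho^2-t^2\ge\sigma_k^2\},\\
\Omega_k(\varrho)=\Omega_k\cap\{|\log(\rho/\varrho)|\le\tfrac1{10}\},\qquad\vartheta_k(\varrho)=\frac{\sigma_k^2}{N\varrho},
\end{gather*}
and write $[w]_\Omega^2=\int_\Omega(|w|^2+|\nabla w|^2)$. We claim that
\begin{equation}\label{induct}
[v_{\lambda_k}]_{\Omega_k(\varrho)}\le\exp\Big(-\frac a{100}\lambda_k\vartheta_k(\varrho)^2\Big)\quad\text{for all }\varrho>0 .
\end{equation}
This holds for $k=0$, as $\Omega_0$ is empty. Assume it for some $k<k_*$, and fix $\varrho$ with $\Omega_{k+1}(\varrho)\ne\emptyset$. Put
$$\lambda=\lambda_{k+1},\qquad w=v_\lambda,\qquad\vartheta=\vartheta_k(\varrho),\qquad\tau=a\lambda\vartheta^2/150 .$$
Then $ch^2\le\vartheta\le3\sigma_k/N\le1$ and $\tau\ge ch^{-2}$. Use \eqref{weight} with $\sigma_*=\sigma_ke^{-3/N}$, so that $\Omega_k$ and $\Omega_{k+1}$ correspond to $Y\ge3$ and $Y\ge2$. All sets below are subsets of $\{\rho\le R+h,\ |Z|\le2\}$.

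\smallskip
\emph{Step 1: the known region.} Let $\mathcal K=\{Y\ge4\}\cup\{Y\ge0,\ \rho\ge R\}$ and $\mathcal B=\{Y\ge0\}\cap(\R\times\p M)$. A time translation by at most $b=\vartheta/20$ changes $\sigma^2$ by at most $2\rho b+b^2\le2\sigma_k^2/N$. It therefore moves $\{Y\ge4\}$ into $\{Y\ge3\}$, and $\{Y\ge0\}$ into $\{|t|\le\rho\}$.

Cover $\{|Z|\le2\}$ by $20$ cells as in \eqref{induct}. Since $10^4>100e^4$, we get $[v_{\lambda_k}]_{\{Y\ge3\}}\le20e^{-a\lambda\vartheta^2}$. Also $w=G_{\lambda'}*v_{\lambda_k}$ with $\lambda\le\lambda'\le2\lambda$, and $\lambda b^2/8=a\lambda\vartheta^2\le L^\beta$. Now \eqref{moll} and \eqref{tip-hyp} yield
\begin{equation}\label{known}
[\p_t^jw]_{\mathcal K}+\|\nabla_\nu\p_t^jw\|_{L^2(\mathcal B)}\le L^CM_j\,e^{-a\lambda\vartheta^2},\qquad[\p_t^jw]_{\{Y\ge0\}}\le L^CM_j,
\end{equation}
where $M_j=((2\lambda)^jj!)^{1/2}$ and $C$ is independent of $j$ and $k$.

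\smallskip
\emph{Step 2: the Carleman estimate.} Let $\chi=\chi_1(Y)\chi_2(Z)\chi_3(\rho)$. Here $\chi_1$ is supported in $[0,5]$ and equals $1$ on $[1,4]$; $\chi_2$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$; and $\chi_3$ equals $1$ for $\rho\le R$ and $0$ for $\rho\ge R+h$. The first two derivatives of $\chi$ are $O(L^C)$. On the support of $\chi$ we have $\Phi\le150\tau=a\lambda\vartheta^2$. Each point of the support of $d\chi$ either satisfies $\Phi\le0$ or lies in $\mathcal K$.

Put $X_j=\|e^\Phi\chi\,\p_t^jw\|$ and $\theta=C_1\vartheta/(\sqrt N\tau)$. Since $\p_t^jw$ solves the wave equation, Lemma \ref{carleman} and \eqref{known} give
$$X_j\le C_1\mathcal E(\chi\,\p_t^jw)\le\theta X_{j+1}+L^CM_{j+1}.$$
Let $J=\lceil a\lambda\vartheta^2\rceil$. For $j\le J$ we have $M_j\le(2\sqrt a\,\lambda\vartheta)^j$, while
$$\theta\cdot2\sqrt a\,\lambda\vartheta=300C_1/\sqrt{aN}\le1/e .$$
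Iterating the inequality, and using $X_J\le e^{a\lambda\vartheta^2}L^CM_J$, we obtain
$$C_1\mathcal E(\chi w)\le\theta^JX_J+L^C\sum_{j<J}\theta^jM_{j+1}\le L^C .$$

On $\{2\le Y\le4,\ |Z|\le\frac1{10},\ \rho\le R\}$ we have $\chi=1$ and $\Phi\ge3\tau$. By Lemma \ref{carleman}, $[w]\le L^Ce^{-3\tau}$ on this set. The rest of $\Omega_{k+1}(\varrho)$ lies in $\mathcal K$. As $3\tau=a\lambda\vartheta^2/50$ and $\tau\ge ch^{-2}$, the factor $L^C$ is absorbed. This proves \eqref{induct} for $k+1$.

\smallskip
Summing over cells, $[v_{\lambda_{k_*}}]$ is negligible on $\Omega_{k_*}\supset\{|t|\le h/2,\ h\le\rho\le R+h\}$. Write $e^{-h^3P}v(0)=G_{\lambda'}*v_{\lambda_{k_*}}(0)$ with $h^3\le1/\lambda'\le2h^3$. The part $|t|\le h/2$ of this integral is negligible on $\{h\le\rho\le R+h\}$ by the Cauchy--Schwarz inequality. The remainder is $O(L^Ce^{-c/h})$. On $\{\rho\ge R\}$ we use \eqref{tip-hyp} directly.
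\end{proof}

\begin{proposition}\label{uc}
Let $r\le R\le4r$, $0<T'\le T$, $\rho_p=d(p,\cdot)-r$, and
$$\D=\{(t,x):\ |t|+\rho_p^+(x)<T',\ \rho_p(x)<R\},\qquad\rho_p^+=\max\{\rho_p,0\}.$$
If a wave $u$ is small in $(-T',T')\times B(p,r)$ and its trace is small in $\D$, then $u$ is small in $\D$.
\end{proposition}

\begin{proof}
Let $\kappa'$ be an exponent for which both hypotheses hold, and put $v=e^{-h'^3P}u$. Take $\kappa<\kappa'$ small, and let $(t_*,x)\in\D_{6h}$. Apply Lemma \ref{tip} to $v(t_*+\cdot)$, with $r'=r-h'$ and with $\rho_p^+(x)+4h$ in place of $R$. The sets occurring in \eqref{tip-hyp} lie in $((-T',T')\times B(p,r))_{h'}$ and $\D_{h'}$, respectively. Hence $e^{-(h^3+h'^3)P}u(t_*)$ is negligible in $H^1(M\cap B(x,h))$. Sum over $O(h^{-n})$ such balls and apply \eqref{coarsen}.
\end{proof}

We shall work on the sets
$$\N=\{x\in M:\ d(x,\Gamma')\le r_0/2\},\qquad\G_h=\N\cup\{x\in M:\ d_\p(x)\ge h^{1/3}\}.$$

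\begin{coro}\label{uc-global}
Let $u$ be a wave such that $\|\nabla_\nu u(t)\|_{L^2(\Gamma_0)}$ is negligible for $|t|\le T_0+4t_0$. Then, for all small $\kappa$ and $h^3/2\le\e\le h^3$, the section $e^{-\e P}u(0)$ is negligible in $L^2(\G_h)$.
\end{coro}

\begin{proof}
Let $x$ be an interior point of $M$. Join some $z\in\Gamma_0$ to $x$ by a path of length less than $T_0+t_0$ that leaves $z$ normally and otherwise lies in the interior. Prolong it backwards to $z^{-2r}$. For small $r$, the $2r$-neighbourhood of the path meets $\p M$ only in $\Gamma_0$. Choose points $p_0=z^{-2r},p_1,\dots,p_l=x$ along the path, with consecutive distances at most $r$.

The ball $B(p_0,r)$ misses $M$. Apply Proposition \ref{uc} with $R=r$ successively at $p_0,p_1,\dots$. Each step decreases $T'$ by $d(p_j,p_{j+1})$, so $u$ is small in $(-2t_0,2t_0)\times B(x,r)$. By compactness, $u$ is small in $(-t_0,t_0)\times\{d_\p>r_0/2\}$.

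It remains to treat $x=z^s$ with $0\le s\le r_0$. If $s\ge h^{1/3}$, apply Proposition \ref{uc} with $r=r_0$, $p=z^{3r_0}$, $R=2r_0$, $T'=t_0$. Then $\D$ does not meet the boundary. If $x\in\N$, apply it with $r=R=r_0$, $p=z^{-r_0}$, $T'=t_0$. In both cases $\{0\}\times B(x,h)\subset\D_h$, and the bounds are uniform in $z$.
\end{proof}

\section{Localization of the transfer operator}\label{sec-transfer}

From now on the data are $\delta$-close.

\subsection{Construction}
Let $\mathcal X=H^1_0((0,T)\times\Gamma;E_1)$ and $W_if=u_i^f(T)$. By Green's formula,
\begin{equation}\label{adjoint}
\ip{W_if,\phi}=\int_0^T\ip{f(T-t),\nabla_\nu\bs_i(t)\phi}_{L^2(\Gamma)}\,dt .
\end{equation}
The trace $\nabla_\nu\bs_i(\cdot)\phi$ is locally square integrable in time for $\phi\in L^2$ \cite[Sec.~2.2]{KOP}, so $W_i:\mathcal X\to L^2(E_i)$ is bounded. Its norm will not be needed.

We recall Blagoveshchenskii's identity \cite[Sec.~3.1]{KOP}. The function $w(t,s)=\ip{u_i^f(t),u_i^{f'}(s)}$ satisfies
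$$(\p_t^2-\p_s^2)w=\ip{f(t),\Lambda_if'(s)}-\ip{\Lambda_if(t),f'(s)}$$
with zero Cauchy data at $t=0$. Thus $w(T,T)$ is half the integral of the right-hand side over $\{0<t<T,\ t<s<2T-t\}$. It follows that $\|W_1^*W_1-W_2^*W_2\|\le C\delta$.

Write $W_i=U_i|W_i|$ for the polar decompositions, and define the contraction
$$\T=U_2U_1^*:L^2(E_1)\to L^2(E_2).$$
Since $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$ for nonnegative operators, and $\T W_1=U_2|W_1|$, $\T^*W_2=U_1|W_2|$, we have
\begin{equation}\label{polar}
\|\T W_1-W_2\|+\|\T^*W_2-W_1\|\le C\sqrt\delta .
\end{equation}
Consequently every statement below remains true when the indices are exchanged and $\T$ is replaced by $\T^*$.

\begin{lemma}\label{trace}
For $1\le\lambda\le L$ and $|t|\le T-t_0$,
$$\big\|\nabla_\nu\bc_2(t)e^{-P_2/2\lambda}\T\phi-\nabla_\nu\bc_1(t)e^{-P_1/2\lambda}\phi\big\|_{L^2(\Gamma_0)}\le Ce^{-c\lambda}\|\phi\| .$$
\end{lemma}

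\begin{proof}
Let $\|\phi\|=1$, and denote the difference of traces by $\xi$. Use \eqref{subord}, and write $G_\lambda'(t-\cdot)=\theta_1+\theta_2$ by means of a fixed cutoff, with $\theta_1$ supported in $(-T,T)$ and $\theta_2$ vanishing on $[-T+t_0/2,T-t_0/2]$. By \eqref{tail}, $\theta_2$ contributes $O(e^{-c\lambda})$ to $\xi$ in $L^2(\Gamma)$.

Since $\bs_i$ is odd, $\theta_1$ enters only through $\theta_1(t')-\theta_1(-t')$, which belongs to $H^1_0(0,T)$ with norm $O(\lambda^C)$. By \eqref{adjoint} and the adjoint of \eqref{polar}, it contributes $O(\lambda^C\sqrt\delta)$ in $H^{-1}(\Gamma)$. As $\sqrt\delta\le e^{-\lambda/2}$, we get $\|\xi\|_{H^{-1}(\Gamma)}\le Ce^{-c\lambda}$.

Let $\zeta\in C_0^\infty(\Gamma)$ equal $1$ on $\Gamma_0$. By \eqref{apriori}, the two connections define equivalent Sobolev norms of order at most one on $\Gamma$. So \eqref{elliptic} gives $\|\zeta\xi\|_{H^{1/2}}\le C\lambda^C$, and the lemma follows by interpolation.
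\end{proof}

We define
$$S_h=e^{-h^3P_2}\,\T\,e^{-h^3P_1},\qquad\|S_h\|\le2 .$$

\begin{lemma}\label{intertwine}
For all small $\kappa$ and $|t|\le t_0$, the operators
$$1_{\G_h}\big(\bc_2(t)S_h-S_h\bc_1(t)\big)\qquad\text{and}\qquad1_{\G_h}(P_2S_h-S_hP_1)$$
have negligible norm.
\end{lemma}

\begin{proof}
Let $\|\phi\|\le2$ and $\psi=(\bc_2(t)\T-\T\bc_1(t))\phi$. Consider the wave $u(t')=\bc_2(t')e^{-P_2/2L}\psi$. We have $2\bc(t')\bc(t)=\bc(t'+t)+\bc(t'-t)$. By Lemma \ref{trace}, each of the two terms of $\nabla_\nu u(t')$ agrees on $\Gamma_0$ with $\nabla_\nu\bc_1(t')\bc_1(t)e^{-P_1/2L}\phi$ up to a negligible error, for $|t'|\le T_0+4t_0$. Corollary \ref{uc-global} shows that $e^{-h^3P_2}\psi$ is negligible on $\G_h$. Taking $\phi=e^{-h^3P_1}\phi_0$ with $\|\phi_0\|\le1$ proves the first claim.

The first operator is an even function of $t$ whose fourth derivative is $O(L^C)$. By Taylor's formula, its second derivative at $t=0$ is also negligible. This is the second claim.
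\end{proof}

\subsection{Locality}
We call points $x,y\in M$ \emph{decoupled} if both $1_{B(x,h)}S_h1_{B(y,h)}$ and $1_{B(y,h)}S_h1_{B(x,h)}$ have negligible norm. A compact set $\mathcal C\subset M$ is \emph{good} if, for all small $\kappa$, all pairs $x\in\mathcal C$, $y\in M$ with $d(x,y)\ge h^{1/3}$ are decoupled, uniformly in $x,y$.

\begin{lemma}\label{band}
Fix $r\in(0,r_0]$ and $R\in[r,4r]$, and let $\rho_p=d(p,\cdot)-r$. Assume one of the following.
\begin{itemize}
\item[(a)] $B(p,r)\cap M=\emptyset$ and $B(p,r+R)\cap\p M\subset\Gamma_0$.
\item[(b)] $B(p,r+R)\subset\operatorname{int}M$, and $\overline{B(p,r)}$ lies in a fixed good set.
\end{itemize}
Then, for all small $\kappa$ and uniformly in $p$, points $x,y\in M$ are decoupled whenever
$$\rho_p^+(x)+4h\le\min\{\rho_p(y),R\}.$$
\end{lemma}

\begin{proof}
Fix a small $\kappa'$. Let $T'\le R$, let $\phi$ be supported in $\{\rho_p\ge T'\}$ with $\|\phi\|\le2$, and put $v(t)=\bc_2(t)S_{h'}\phi$. We check the hypotheses of Proposition \ref{uc} for $v$.

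In case (a), the interior hypothesis is empty. By Lemma \ref{trace}, $\nabla_\nu v(t)$ agrees on $\Gamma_0$ with $\nabla_\nu\bc_1(t)e^{-2h'^3P_1}\phi$ up to a negligible error. By Lemma \ref{speed}, the latter is negligible where $\rho_p+|t|\le T'-h'$.

In case (b), the boundary hypothesis is empty. By Lemma \ref{intertwine}, $v(t)$ agrees on $B(p,r)$ with $S_{h'}\bc_1(t)\phi$ up to a negligible error. The section $\bc_1(t)\phi$ is supported in $\{\rho_p\ge T'-|t|\}$. Since the ball is good, $v(t)$ is negligible in $L^2(B(p,r))$ for $|t|\le T'-h'^{1/3}$. Interpolation with the $H^2$-bound makes it negligible in $H^1(B(p,r-h'))$. By \eqref{coarsen}, $v$ is small in $(-T',T')\times B(p,r)$.

Thus, for all small $\kappa$ and $\e=h^3-h'^3$, the operator
$$1_{\{\rho_p^+\le T'-h\}}\,e^{-\e P_2}S_{h'}\,1_{\{\rho_p\ge T'\}}$$
has negligible norm, uniformly in $T'\le R$. Take $T'=\rho_p^+(x)+2h$. By Lemma \ref{speed}, $1_{\{\rho_p<T'\}}e^{-\e P_1}1_{B(y,h)}$ has negligible norm. Since $S_h=e^{-\e P_2}S_{h'}e^{-\e P_1}$, so does $1_{B(x,h)}S_h1_{B(y,h)}$. The same argument for $S_h^*$ gives the other bound.
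\end{proof}

\begin{lemma}\label{local}
For all small $\kappa$, all pairs $x\in\G_h$, $y\in M$ with $d(x,y)\ge h^{1/3}$ are uniformly decoupled.
\end{lemma}

\begin{proof}
In each step, $y\in M$ satisfies $d(x,y)\ge h^{1/3}$.

\smallskip
\emph{Step 1: the set $\N$ is good.} Let $x\in\N$. We use Lemma \ref{band}(a) with $r=R=r_0$.

If $d(x,y)\ge4r_0$, let $z$ be the boundary point nearest to $x$, and let $p=z^{-r_0}$. Then $\rho_p(x)\le r_0/2$ and $\rho_p(y)\ge r_0$, so $x,y$ are decoupled.

Otherwise, label the pair as $x',y'$ with $d_\p(x')\le d_\p(y')$, and let $z$ be the boundary point nearest to $x'$. Then $d(z,\Gamma')\le5r_0$. Put $o=z^{-2r_0}$ and $p=z^{-r_0}$. The normal geodesic through $o,p,x'$ is minimizing, and
$$d(o,y')\ge2r_0+d_\p(y')\ge d(o,x').$$
Lemma \ref{separate} gives $\rho_p(y')\ge\rho_p(x')+4h$, where $\rho_p(x')=d_\p(x')\le r_0/2$. Again the pair is decoupled.

\smallskip
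\emph{Step 2: compact subsets of the interior are good.} Suppose that $r\le r_0$, that $B(o,6r)\subset\operatorname{int}M$, and that $\overline{B(o,2r)}$ is good. We claim that $\overline{B(o,3r)}$ is good. Let $2r<d(o,x)\le3r$. We may assume $d(o,y)>2r$, and we use Lemma \ref{band}(b) with $R=4r$.

If $d(o,y)\le d(o,x)-4h$, apply it to $B(o,r)$ with $x$ and $y$ exchanged. Otherwise let $p\in[ox]$ satisfy $d(o,p)=r$. Then $d(p,y)\ge d(p,x)+4h$ by Lemma \ref{separate}, and we apply it to $B(p,r)$. This proves the claim.

The interior of $M$ is connected and contains a ball lying in $\N$. A finite chain of such steps, with $r$ small, reaches a neighbourhood of any interior point. Step 2 follows by compactness.

\smallskip
\emph{Step 3: the boundary layer.} By Step 2 it remains to consider $h^{1/3}\le d_\p(x)\le r_0$ and $d_\p(y)\le r_0$. Label the pair so that $d_\p(x')\ge d_\p(y')$, and let $z$ be the boundary point nearest to $x'$. Put $o=z^{4r_0}$ and $p=z^{3r_0}$. Then
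$$d(o,y')\ge4r_0-d_\p(y')\ge d(o,x').$$
With $r=r_0$, Lemma \ref{separate} gives $\rho_p(y')\ge\rho_p(x')+4h$. Moreover $\rho_p(x')=2r_0-d_\p(x')\le2r_0-h^{1/3}$. Now apply Lemma \ref{band}(b) with $R=2r_0$.
\end{proof}

We fix $\kappa$ so that Lemmas \ref{intertwine} and \ref{local} hold, and write $S=S_h$, $\G=\G_h$ and $\eta=h^{1/3}$.

\begin{proposition}\label{transfer}
The operator $S$ maps $L^2(E_1)$ into $D(P_2)$, and $\|S\|\le2$. For $f\in D(P_1)$ and real $b\in C^1(M)$,
\begin{align}
\|1_\G(P_2S-SP_1)f\|&\le C\eta\|f\|,\label{S1}\\
\|1_\G(bS-Sb)\|&\le C\eta\|b\|_{C^1},\label{S2}\\
\|\nabla_\nu Sf-\nabla_\nu f\|_{L^2(\Gamma_0)}&\le C\eta\|f\|_{H^2}.\label{S3}
\end{align}
\end{proposition}

\begin{proof}
The bound \eqref{S1} follows from Lemma \ref{intertwine}.

For \eqref{S2}, partition $M$ into the Voronoi cells $Q_\alpha$ of a maximal $\eta$-separated set. By Lemma \ref{local}, the blocks $1_{\G\cap Q_\alpha}S1_{Q_\beta}$ with $d(Q_\alpha,Q_\beta)\ge\eta$ have negligible sum. In any other block, subtracting a constant from $b$ shows that the commutator has norm at most $C\eta\|b\|_{C^1}$. Each row and column contains at most $C$ such blocks, so the Schur test applies.

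For \eqref{S3}, Lemma \ref{trace} replaces $\nabla_\nu Sf$ by $\nabla_\nu e^{-2h^3P_1}f$ with a negligible error. The section $e^{-2h^3P_1}f-f$ has $H^2$-norm at most $C\|f\|_{H^2}$ and $H^1$-norm at most $Ch^{3/2}\|f\|_{H^2}$. Now use \eqref{elliptic}.
\end{proof}

\section{Reconstruction of the gauge}\label{sec-gauge}

We choose two coarser scales,
$$\ell=\eta^{\frac1{n+2}},\qquad\ell_1=\ell^{\frac1{2n+6}} .$$
Let $\psi(|y|)$ be a real smooth function supported in the open unit ball of $\R^n$, with $L^2$-norm one. For $x\in M_\ell=\{d_\p\ge2\ell\}$, put
$$\psi_x=\ell^{-n/2}\psi\big(d(x,\cdot)/\ell\big),\qquad J^i_xv=\psi_x\,\Pi^i_xv\quad(v\in E_{i,x}),$$
where $\Pi^i_x$ is defined in geodesic normal coordinates. These sections are supported in $\G$. Define
$$\Theta(x)=(J^2_x)^*\,S\,J^1_x:\ E_{1,x}\to E_{2,x}.$$
This is a smooth section of $\operatorname{Hom}(E_1,E_2)$ over $M_\ell$, and $|\Theta|\le C$. We denote by $\nabla\Theta=\nabla^2\Theta-\Theta\nabla^1$ its covariant derivative.

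\subsection{The interior}

\begin{lemma}\label{parallel}
On $M_\ell$ we have $|\nabla\Theta|+|V_2\Theta-\Theta V_1|\le C\ell$.
\end{lemma}

\begin{proof}
Let $v\in E_{1,x}$ and $v'\in E_{2,x}$ be unit vectors. Put $f=J^1_xv$ and $\phi=J^2_xv'$, so that $\|P_1f\|+\|P_2\phi\|\le C\ell^{-2}$.

Let $X\in T_xM$ be a unit vector. Let $b$ be a function with bounded $C^1$-norm that equals $\ip{X,\exp_x^{-1}(\cdot)}$ on $B(x,\ell)$, and let $D_b=[P,b]=-2\nabla_{\nabla b}-\Delta b$. By \eqref{S1} and \eqref{S2}, with errors $O(\eta\ell^{-2})$,
\begin{align*}
\ip{SD_bf,\phi}&=\ip{SP_1(bf),\phi}-\ip{S(bP_1f),\phi}\\
&\approx\ip{S(bf),P_2\phi}-\ip{SP_1f,b\phi}\approx\ip{Sf,bP_2\phi}-\ip{Sf,P_2(b\phi)}=-\ip{Sf,D_b\phi}.
\end{align*}

Now move $x$ with velocity $X$, transporting $v$ and $v'$ in parallel. By the first variation formula and Gauss' lemma, the derivative of $\psi_x$ is $-\ip{\nabla b,\nabla\psi_x}$. The derivative of $\Pi_xv$ is $O(\ell)$ on $B(x,\ell)$, being the curvature flux through a thin geodesic triangle. On the same ball $\nabla\Pi_xv=O(\ell)$ and $\Delta b=O(\ell)$. So the derivatives of $f$ and $\phi$ equal $\frac12D_bf$ and $\frac12D_b\phi$, up to $O(\ell)$ in $L^2$. Therefore
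$$\ip{(\nabla_X\Theta)v,v'}=\tfrac12\big(\ip{SD_bf,\phi}+\ip{Sf,D_b\phi}\big)+O(\ell)=O(\ell+\eta\ell^{-2}).$$

For the potentials, put $\tilde f=1_{B(x,\ell)}\Pi^1_xv$ and $\tilde\phi=1_{B(x,\ell)}\Pi^2_xv'$. The function $\psi_x$ is radial, $\Pi_xv$ is radially parallel, and $\nabla^*\nabla\Pi_xv=O(\ell)$. Hence, in $L^2$,
$$P_1f=-(\Delta\psi_x)\tilde f+J^1_xV_1(x)v+O(\ell),\qquad P_2\phi=-(\Delta\psi_x)\tilde\phi+J^2_xV_2(x)v'+O(\ell).$$
By \eqref{S2}, both $\ip{S((\Delta\psi_x)\tilde f),\psi_x\tilde\phi}$ and $\ip{S(\psi_x\tilde f),(\Delta\psi_x)\tilde\phi}$ equal $\ip{S\tilde f,\psi_x(\Delta\psi_x)\tilde\phi}$ up to $O(\eta\ell^{-3})$. These terms cancel in $\ip{SP_1f,\phi}-\ip{Sf,P_2\phi}=O(\eta)$, which leaves
$$\ip{(\Theta V_1-V_2\Theta)v,v'}=O(\ell+\eta\ell^{-3}).$$
Since $\eta\le\ell^4$, the lemma follows.
\end{proof}

\begin{lemma}\label{pairing}
For Lipschitz sections $f$ of $E_1$ and $\phi$ of $E_2$,
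$$\Big|\ip{Sf,\phi}-\int_{M_\ell}\ip{\Theta f,\phi}\Big|\le C\ell^{1/2}\|f\|_{C^{0,1}}\|\phi\|_{C^{0,1}} .$$
\end{lemma}

\begin{proof}
Normalize both norms to one. The function $\omega(y)=\int_{M_\ell}\psi_x(y)^2\,dx$ is bounded, and equals $1+O(\ell^2)$ where $d_\p\ge3\ell$. Thus $\|(1-\omega)\phi\|\le C\ell^{1/2}$. By \eqref{S2},
$$\ip{Sf,\omega\phi}=\int_{M_\ell}\ip{\psi_xSf,\psi_x\phi}\,dx=\int_{M_\ell}\ip{S(\psi_xf),\psi_x\phi}\,dx+O(\eta\ell^{-n/2-1}),$$
and the error is $O(\ell)$. Finally, $\psi_xf=J^1_xf(x)+O(\ell)$ and $\psi_x\phi=J^2_x\phi(x)+O(\ell)$ in $L^2$.
\end{proof}

\subsection{The boundary}
We first extend $\Theta$ to all of $M$. Let $\chi$ be a fixed smooth function on $[0,\infty)$ with values in $[0,1]$, equal to $1$ near $0$ and supported in $[0,r_0)$. Define $\pi:M\to M_\ell$ by $\pi(z^s)=z^{s+3\ell\chi(s)}$ in the collar, and as the identity elsewhere. Replace $\Theta(x)$ by the parallel transport of $\Theta(\pi(x))$ to $x$ along the normal.

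The transport is over a length at most $3\ell$. By \eqref{apriori}, it changes the covariant derivative and the potentials by $O(\ell)$. On $M_\ell$ it changes $\Theta$ by $O(\ell^2)$. So from now on $\Theta$ is smooth on $M$,
\begin{equation}\label{theta}
|\Theta|\le C,\qquad|\nabla\Theta|+|V_2\Theta-\Theta V_1|\le C\ell\quad\text{on }M,
\end{equation}
and Lemma \ref{pairing} holds with the integral taken over $M$.

\begin{lemma}\label{boundary}
If $z\in\p M$ and $d(z,\Gamma')\le r_0/4$, then $|\Theta(z)-\Id|\le C\ell_1$.
\end{lemma}

\begin{proof}
Use boundary normal coordinates $y=(y',y_n)$ centred at $z$, and the corresponding gauges $\Pi^i_z$. Fix a smooth $\beta\ge0$ supported in $\{|y|<1\}$ with $\beta(0)>0$, and a smooth $\beta'$ supported in $\{|y|<2\}$ that equals $1$ on $\{|y|\le1\}$. For unit vectors $v,v'\in E_z$, put
$$a=y_n\,\beta(y/\ell_1),\quad a'=\beta'(y/\ell_1),\quad f=a\,\Pi^1_zv,\quad\phi=a'\,\Pi^2_zv' .$$
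Then $f\in D(P_1)$, $\|f\|_{H^2}\le C$, and $\phi$ is supported in $\N$. Let
$$I=\int_{\p M}\p_\nu a=-\int_M\Delta a\ge c\,\ell_1^{n-1}.$$

Since $Sf$ vanishes on $\p M$, Green's formula gives
$$\ip{P_2Sf,\phi}-\ip{Sf,P_2\phi}=\int_{\p M}\ip{\nabla_\nu Sf,\phi},$$
where $P_2$ acts on $\phi$ as a differential operator. As $|\mathfrak a|\le K$, we have $\Pi^2_zv'=\Pi^1_zv'+O(\ell_1)$ on the boundary part of the support of $\phi$. By \eqref{S1} and \eqref{S3},
\begin{equation}\label{green}
\ip{SP_1f,\phi}-\ip{Sf,P_2\phi}=I\ip{v,v'}+O(\ell_1^n+\eta).
\end{equation}

By \eqref{radial}, on the supports we have the pointwise expansions
$$P_1f=-(\Delta a)\Pi^1_zv+O(\ell_1),\qquad P_2\phi=-(\Delta a')\Pi^2_zv'+O(1).$$
The remainders contribute $O(\ell_1^{n+1})$ to \eqref{green}. Apply Lemma \ref{pairing} to the main terms. Since $a'=1$ on the support of $a$, the left-hand side of \eqref{green} equals
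$$-\int_M\Delta a\,\ip{\Theta\Pi^1_zv,\Pi^2_zv'}+O\big(\ell_1^{n+1}+\ell^{1/2}\ell_1^{-3}\big).$$
By \eqref{theta} and \eqref{radial}, the inner product here equals $\ip{\Theta(z)v,v'}+O(\ell_1^2)$. Also $\int|\Delta a|\le C\ell_1^{n-1}$ and $\ell^{1/2}\ell_1^{-3}=\ell_1^n$. Hence $I\ip{(\Theta(z)-\Id)v,v'}=O(\ell_1^n)$.
\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $\omega=\ell_1^{1/2}$. Then $\omega=L^{-\gamma}$ with $\gamma=\kappa/(12(n+2)(n+3))$. Let $\Theta_0=\Theta|_{\Gamma}$, viewed as an endomorphism of $E_1|_\Gamma$, and let $\Gamma_1=\{z\in\p M:d(z,\Gamma')<r_0/8\}$.

We first show that $\mathfrak a$ is small on $\Gamma_1$. Take a unit speed geodesic $z(s)$, $0\le s\le\omega$, of $\p M$ starting in $\Gamma_1$, and a $\nabla^1$-parallel frame along it. In this frame \eqref{theta} reads
$$\frac d{ds}\Theta_0+\mathfrak a(\dot z)\Theta_0=O(\ell).$$
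Integrate over $[0,\omega]$, using Lemma \ref{boundary} and $|\nabla\mathfrak a|\le K$. This gives $\omega|\mathfrak a(\dot z(0))|\le C(\ell_1+\omega^2)$. Hence, on $\Gamma_1$,
$$|\mathfrak a|\le C\omega,\qquad|\Theta_0-\Id|\le C\ell_1,\qquad|\nabla^1\Theta_0|\le C\omega .$$

Extend $\Theta_0^{-1}-\Id$ from $\Gamma_1$ to the collar by $\nabla^1$-parallel transport along normals. Multiply it by a fixed cutoff that equals $1$ on $\Gamma'$ and is supported in the collar over $\Gamma_1$. By the curvature bound, the resulting section $H$ of $\operatorname{End}E_1$ satisfies $|H|+|\nabla H|\le C\omega$. Then $\widetilde\Theta=\Theta(\Id+H)$ is the identity over $\Gamma'$, and
$$|\nabla\widetilde\Theta|+|V_2\widetilde\Theta-\widetilde\Theta V_1|\le C\omega\quad\text{on }M .$$

The endomorphism $\widetilde\Theta^*\widetilde\Theta$ is the identity over $\Gamma'$ and has covariant derivative $O(\omega)$. Since $M$ is connected, $\widetilde\Theta^*\widetilde\Theta=\Id+O(\omega)$ everywhere. The two bundles have the same rank, so for small $\delta$
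$$\U=\widetilde\Theta\,(\widetilde\Theta^*\widetilde\Theta)^{-1/2}$$
is a smooth unitary isomorphism, equal to the identity over $\Gamma'$. The binomial series gives $|\U-\widetilde\Theta|+|\nabla\U|\le C\omega$. Finally,
$$\U^{-1}\nabla^2\,\U-\nabla^1=\U^{-1}(\nabla\U),\qquad\U^{-1}V_2\,\U-V_1=\U^{-1}(V_2\,\U-\U V_1),$$
and both are $O(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\Gamma'=\Gamma=\p M$, $\nabla^1=d+B$ and $\nabla^2=d+A$. The $C^2$-bounds imply \eqref{apriori}, with a constant depending only on $K$ and $(M,g)$. They also make the covariant and the ordinary $H^1$-norms on the boundary uniformly equivalent. The isomorphism in Theorem \ref{main1} is a smooth map $U:M\to U(k)$ with $U|_{\p M}=\Id$, and
$$U^{-1}(d+A)U-(d+B)=U^{-1}dU+U^{-1}AU-B .\qedhere$$
\end{proof}

\end{document}
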